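\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{enumerate,bbm,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\mF}{\mathbbm F}
\newcommand{\mG}{\mathbbm G}
\newcommand{\rr}{\mathbbm r}
\newcommand{\rs}{\mathbbm s}
\newcommand{\rt}{\mathbbm t}
\newcommand{\qq}{\mathbbm q}
\newcommand{\uu}{\mathbbm u}
\newcommand{\ve}{\varepsilon}
\newcommand{\gen}{\mathtt g}
\newcommand{\px}{\C\langle x\rangle}
\newcommand{\rx}{\C(\!\langle x\rangle\!)}
\DeclareMathOperator{\opm}{M}
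\DeclareMathOperator{\oph}{H}
\DeclareMathOperator{\hdom}{hdom}
\DeclareMathOperator{\spa}{span}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
\newcommand{\mat}[1]{\opm_{#1}(\C)}
\newcommand{\her}[1]{\oph_{#1}(\C)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[A nonconvex Positivstellensatz and quasidiagonality]{A Nonconvex Free Positivstellensatz and a Characterization of Quasidiagonality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Positivstellensatz for matrix evaluations on free semialgebraic sets that need be neither convex nor bounded. Consider any finite system of strict noncommutative rational matrix inequalities, together with a linear operator inequality. An operator-valued rational function is positive semidefinite on the matrix solutions of this system if and only if it has a weighted sum-of-squares certificate with a denominator and with coefficients in a stably finite $C^*$-algebra. The certificate satisfies an explicit degree bound. We deduce that a unital $C^*$-algebra is quasidiagonal if and only if its minimal tensor product with every stably finite $C^*$-algebra is stably finite. The MF property, the existence of an amenable trace and Connes embeddability have analogous characterizations. In particular, asymptotically split extensions of quasidiagonal $C^*$-algebras are quasidiagonal. This answers a question of Brown and Dadarlat and proves a conjecture of Blackadar and Kirchberg on extensions.
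\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{s:intro}

Artin's theorem has a relative form. Given real polynomials $f$ and $g\ne0$, one has $f\ge0$ on the set $\{g>0\}$ if and only if
\begin{equation}\label{e:artin}
t^2f=\sigma_0+\sigma_1g
\end{equation}
for a nonzero polynomial $t$ and sums of squares $\sigma_0,\sigma_1$ \cite{BCR}. Nothing is assumed about the shape of the set. For noncommuting variables evaluated on matrices of all sizes, equally complete results are known for global positivity, by Helton \cite{Hel} and McCullough \cite{McC}, and for positivity on convex sets \cite{HKM,Zal,JKM}. Vol\v{c}i\v{c} \cite{Vol} proved their counterparts for rational functions, and Jindal, Klep and Vol\v{c}i\v{c} \cite{JKV} recently treated rational functions with operator coefficients on convex sets given by operator pencils.

Without convexity, the basic result is the theorem of Helton and McCullough \cite{HM}. It requires bounded sets and strict positivity, and it tests positivity on Hilbert space operators. Matrices are not enough for its certificates, since a system of inequalities can have operator solutions and no matrix solutions. Problems about quasidiagonality, the MF property and Connes embeddability are all instances of this discrepancy.

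One property that separates matrices from operators is finiteness: a left invertible square matrix is invertible. It persists when a matrix algebra is tensored with a stably finite $C^*$-algebra. We show that this principle, combined with sums of squares, accounts for every positivity statement on the matrix solutions of a system of strict inequalities. The result is a free analog of \eqref{e:artin}.

\subsection{Notation and setting}

Let $x=(x_1,\dots,x_\gen)$ be self-adjoint noncommuting variables, $\px$ the free algebra and $\rx$ the free skew field. Fix nondegenerate rational expressions $r_1,\dots,r_N$ representing $\rr_1,\dots,\rr_N\in\rx$, and let $\hdom r$ be the set of hermitian matrix tuples at which all of them are defined. We study hermitian elements
\[
\mF=\sum_{i=1}^NC_i\otimes\rr_i\in\cB(\cK)\otimes\rx,
\qquad
\mG=\sum_{i=1}^NG_i\otimes\rr_i\in\mat{h}\otimes\rx,
\]
where $\cK\ne0$ is a Hilbert space and $h\ge1$. Several constraints are combined into one $\mG$ by a direct sum.

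Choose a joint linear representation $\rr_i=u_i^*M^{-1}v$, where $M$ is an affine pencil of size $e\ge1$ (Subsection~\ref{ss:lin}). The entries of our certificates come from the space
\[
V=\spa_\C\{1,x_1,\dots,x_\gen,\ \text{the entries of $M^{-1}$ and their adjoints}\},
\]
whose dimension is at most $1+\gen+2e^2$. If the $r_i$ are polynomials of degree at most $\delta\ge1$, we choose $M$ so that $V$ consists of the polynomials of degree at most $\delta$.

As in \cite{JKV}, we also allow a convex constraint given by a pencil $L=I_\cH+\sum_jL_jx_j$ with $L_j=L_j^*\in\cB(\cH)$. Let $\cD(L)$ be the set of hermitian matrix tuples $X$ with $L(X)\succeq0$, and let $\cS_{L\oplus1}\subseteq\cB(\cH\oplus\C)$ be the operator system spanned by the coefficients of $L\oplus1$. Linear maps are applied to pencils and rational functions coefficientwise.

All $C^*$-algebras are unital and nonzero, except in Corollary~\ref{c:ext}. Such an algebra $B$ is \emph{stably finite} if every isometry in every $\opm_n(B)$ is unitary. It is \emph{properly infinite} if it contains two isometries with orthogonal ranges. The algebraic tensor product of two $C^*$-algebras is denoted by $\odot$.

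\subsection{Main results}

The first theorem assumes neither convexity nor boundedness of the set, and it does not require strict positivity of $\mF$.

\begin{thmA}\label{t:A}
We have
\begin{equation}\label{e:pos}
\mF(X)\succeq0\qquad\text{for every }X\in\cD(L)\cap\hdom r\text{ with }\mG(X)\succ0
\end{equation}
if and only if there exist
\begin{enumerate}[\rm (i)]
\item a stably finite $C^*$-algebra $B$, a projection $p\in B$, and a unital complete order embedding $\iota:\cB(\cK)\to pBp$;
\item a completely positive map $\psi:\cS_{L\oplus1}\to B$;
\item elements $\rt,\rs\in B\otimes V$, a column $\qq\in(B\otimes V)^h$ and a row $\uu\in(B\otimes V)^{1\times(h+2)}$,
\end{enumerate}
such that
\begin{equation}\label{e:cert}
\rt^*\bigl(1-p+\iota(\mF)\bigr)\rt=\rs^*\rs+\qq^*\mG\qq+\psi(L\oplus1),
\qquad
\uu\col(\rt,\rs,\qq)=1.
\end{equation}
If $\dim\cK<\infty$, then $B$ can be chosen separable and $\iota$ multiplicative.
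\end{thmA}

For scalar $\mF$, the term $\iota(\mF)$ is $p\otimes\mF$ with $p\ne0$. The certificate works as follows. At a point $X$ as in \eqref{e:pos}, the two identities force $\rt(X)$ to be left invertible. Stable finiteness makes it invertible, and then $\mF(X)\succeq0$. Subsection~\ref{ss:sharp} shows that $B$ cannot in general be finite-dimensional.

A polynomial certificate can also be evaluated at operators. If $\mF$ fails to be positive at an operator solution of the constraints, then $\rt$ is left invertible there, but not invertible. The absence of matrix approximations therefore produces a proper isometry in a tensor product. This leads to the next two theorems; the approximation properties in them are recalled in Section~\ref{s:approx}.

\begin{thmA}\label{t:B}
Let $A$ be a $C^*$-algebra.
\begin{enumerate}[\rm (a)]
\item $A$ is quasidiagonal if and only if $A\otimes_{\min}B$ is stably finite for every stably finite $C^*$-algebra $B$.
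\item $A$ is MF if and only if, for every stably finite $C^*$-algebra $B$, some $C^*$-completion of $A\odot B$ is stably finite.
\end{enumerate}
\end{thmA}

\begin{thmA}\label{t:C}
Let $A$ be a $C^*$-algebra.
\begin{enumerate}[\rm (a)]
\item $A$ has no amenable trace if and only if $A\otimes_{\min}B$ is properly infinite for some stably finite $C^*$-algebra $B$.
\item $A$ has no hyperlinear trace if and only if $A\otimes_{\max}B$ is properly infinite for some stably finite $C^*$-algebra $B$.
\end{enumerate}
\end{thmA}

Theorem~\ref{t:B} allows one to prove quasidiagonality without constructing any matrices. Call an extension $0\to J\to E\xrightarrow{\varrho}A\to0$ \emph{asymptotically split} if there is an asymptotically multiplicative net of completely positive contractions $\sigma_i:A\to E$ with $\varrho\sigma_i\to\id_A$ pointwise in norm. Split extensions are the simplest examples. If $A$ is separable and nuclear, complete positivity is no restriction, by the Choi--Effros lifting theorem.

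\begin{cor}\label{c:ext}
Let $0\to J\to E\to A\to0$ be an asymptotically split extension of not necessarily unital $C^*$-algebras. If $J$ and $A$ are quasidiagonal, then so is $E$.
\end{cor}

\begin{proof}
Adjoin units to $E$ and $A$ and extend the $\sigma_i$ unitally; this affects neither the hypotheses nor the conclusion. Let $B$ be stably finite and let $\otimes=\otimes_{\min}$. By Theorem~\ref{t:B}(a), the algebras $A\otimes B$ and $\C1+J\otimes B$ are finite. Since $B$ can be replaced by $\opm_n(B)$, the same theorem reduces the claim to showing that every isometry $z\in E\otimes B$ is invertible.

The isometry $(\varrho\otimes\id)(z)$ is unitary. Put $y_i=(\sigma_i\varrho\otimes\id)(z)$. Approximating $z$ by sums of elementary tensors gives
\[
y_i^*y_i\to1,\qquad y_iy_i^*\to1,\qquad\dist(z-y_i,J\otimes B)\to0.
\]
Hence $z-y\in J\otimes B$ for some invertible $y$. Then $zy^{-1}$ is a left invertible element of $\C1+J\otimes B$, so it is invertible.
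\end{proof}

\begin{cor}\label{c:groups}
A discrete group $\Gamma$ is nonamenable if and only if $C_r^*(\Gamma)\otimes_{\min}B$ is properly infinite for some stably finite $B$. A $\mathrm{II}_1$ factor $A$ fails to be Connes embeddable if and only if $A\otimes_{\max}B$ is properly infinite for some stably finite $B$.
\end{cor}

\begin{proof}
The algebra $C_r^*(\Gamma)$ has an amenable trace exactly when $\Gamma$ is amenable \cite[Section 6.3]{BO}. A $\mathrm{II}_1$ factor has only one tracial state, and this state is hyperlinear exactly when the factor is Connes embeddable. Apply Theorem~\ref{t:C}.
\end{proof}

\subsection{Relation to earlier work}

For $\mG=1$, Theorem~\ref{t:A} concerns the sets and functions of \cite{JKV}. In that convex case their conclusion is sharper, as it needs no denominator. A special family of nonconvex quadratic constraints is treated in \cite[Subsection 5.4]{Vol}. Those papers separate $\mF$ from a cone and then build a matrix point. Our argument instead builds the coefficient algebra, out of free skew fields in auxiliary variables.

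The ``only if'' part of Theorem~\ref{t:B}(a) is known \cite[Lemma 4]{GS}. Ozawa \cite{Oza} used it to show that the hyperfinite $\mathrm{II}_1$ factor is not quasidiagonal. The converse says that this obstruction is complete. It also turns the question whether stably finite nuclear algebras are quasidiagonal \cite[Question 7.3.1]{BK} into a question about finiteness of tensor products; we do not settle that question.

The split case of Corollary~\ref{c:ext} was asked in \cite[Question 10.7]{Bro} and in \cite{BD}, where it is proved when the ideal or the quotient is nuclear. For separable nuclear algebras, Corollary~\ref{c:ext} is \cite[Conjecture 7.1.6]{BK}. It was known when the quotient satisfies the UCT \cite[Corollary 3.8]{BD}.

Haagerup \cite{Haa} showed that $B$ has no tracial state exactly when $B\otimes_{\min}C_r^*(F_\infty)$ is properly infinite. That such a $B$ can be stably finite is OpenAI's recent solution of Kaplansky's quasitrace problem \cite{OAI}; see \cite{BR} for an exposition of its proof, which uses vector bundles. For free groups, Corollary~\ref{c:groups} is thus due to \cite{OAI}. Our proof does not use that result.

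Theorem~\ref{t:AB} is a free, multivariable version of the theorem of Amer and Brumer on pairs of quadratic forms \cite{Ame,Bru}. Its proof relies on Cohn's theory of linear matrices, in the form given in \cite{FR}. Self-adjoint linearization \cite{HMS}, the $C^*$-seminorm of a quadratic module \cite{Cim}, and the translation between positive pencils and completely positive maps \cite{HKM,Zal} are standard tools.

\subsection{Guide to the paper}

Background is collected in Section~\ref{s:prelim}. In Section~\ref{s:iso} we compute the Witt index of a hermitian pencil over the free skew field. Section~\ref{s:minimax} uses this to prove a minimax theorem for the inertia of pencils, which is where the algebra $B$ is constructed. Theorem~\ref{t:A} is proved in Section~\ref{s:pos}, and Theorems~\ref{t:B} and~\ref{t:C} in Section~\ref{s:approx}.

\section{Preliminaries}\label{s:prelim}

We write $\her{n}$ for the hermitian $n\times n$ matrices. For a hermitian matrix $H$, let $\nu(H)$ be the number of its nonnegative eigenvalues. This is the largest dimension of a subspace on which the form $H$ is positive semidefinite. A \textbf{matrix convex set} is a nonempty union $\cW=\bigcup_n\cW_n$ of sets $\cW_n\subseteq\her{n}^\gen$ that is closed under direct sums and under the maps $X\mapsto Y^*XY$ for isometries $Y$. Pencils are affine: $\Omega=\Omega_0+\sum_j\Omega_jx_j$ and $\Omega(X)=\Omega_0\otimes I+\sum_j\Omega_j\otimes X_j$.

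\subsection{Free skew field}

We refer to \cite{Coh,KVV} for the construction of $D=\rx$. Its involution is conjugate linear and fixes each $x_j$. The rank over $D$ of a matrix over $\px$ is its inner rank \cite{Coh}. For pencils it is described by the following theorem.

\begin{prop}[{\cite[Theorem 1]{FR}}]\label{p:FR}
Let $P$ be an $l\times n$ pencil of rank $\rho<\min\{l,n\}$ over $D$. After multiplication on both sides by invertible complex matrices,
\[
P=\begin{pmatrix}P_{11}&0\\P_{21}&P_{22}\end{pmatrix},
\]
where $P_{ii}$ has size $l_i\times n_i$ and $n_1+l_2=\rho$.
\end{prop}

We also use the standard fact that multiplication is a bijection
\begin{equation}\label{e:epic}
D\otimes_{\px}D\longrightarrow D.
\end{equation}
Indeed, consider the elements $c\in D$ with $ac\otimes b=a\otimes cb$ for all $a,b\in D$. They form a subring that contains $\px$ and is closed under inverses, so they exhaust $D$.

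\subsection{Linear representations}\label{ss:lin}

Take the direct sum of linear representations of the expressions $r_i$; see \cite[Theorem 4.2]{HMS} or \cite[Section 2.2]{JKV}. This gives a pencil $M$ of size $e$ and vectors $u_1,\dots,u_N,v\in\C^e$ such that $\rr_i=u_i^*M^{-1}v$ and
\[
\hdom r=\{X\text{ hermitian}:\det M(X)\ne0\}.
\]
Rational identities hold at all matrix points where their terms are defined \cite{KVV}. Thus evaluation at $X\in\hdom r$ is a $*$-homomorphism on the algebra generated by $V$.

For polynomials of degree at most $\delta$ we always use the following representation. Index the coordinates by the words $\omega$ of length at most $\delta$, let $v$ be the basis vector of the empty word, and set
\[
(M\xi)_\emptyset=\xi_\emptyset,\qquad(M\xi)_{x_j\omega}=\xi_{x_j\omega}-x_j\xi_\omega.
\]
Then $M$ is unipotent, $M^{-1}v$ is the column of all these words, and the nonzero entries of $M^{-1}$ are words of length at most $\delta$. In this case elements of $V$ can be evaluated at self-adjoint tuples in any $C^*$-algebra.

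\subsection{Finite $C^*$-algebras}

In a $C^*$-algebra, $b\succ0$ means that $b$ is positive and invertible. A rectangular matrix $t$ is left invertible if and only if $t^*t\succ0$, and then $t(t^*t)^{-1/2}$ is an isometry. So a $C^*$-algebra is finite if and only if its left invertible elements are invertible. Stable finiteness passes to subalgebras, corners, matrix algebras, products and norm ultraproducts.

Quasitraces, by which we mean normalized $2$-quasitraces, are needed only for the easier half of Theorem~\ref{t:C}. Every stably finite $C^*$-algebra has a quasitrace, and no properly infinite one does. Quasitraces are uniformly Lipschitz and extend to matrix algebras. For a quasitrace $\sigma$, the set $\{b:\sigma(b^*b)=0\}$ is a closed ideal, and $\sigma$ descends to the quotient. See \cite{BH} or \cite[Theorem 1.7 and Proposition 1.12]{BR}.

\section{Isotropic subspaces of hermitian pencils}\label{s:iso}

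This section is purely algebraic. Theorem~\ref{t:AB} shows that passing from $\C$ to the free skew field does not increase the largest dimension of a totally isotropic subspace of a pencil. Proposition~\ref{p:generic} applies this to constant forms restricted to a generic subspace.

\begin{thm}\label{t:AB}
Let $\Omega=\Omega_0+\sum_j\Omega_jx_j$ be a hermitian pencil of size $m$ and let $D=\rx$. Suppose that $q\in D^{m\times k}$ has rank $k\ge1$ and $q^*\Omega q=0$. Then there is a subspace $Z\subseteq\C^m$ with $\dim Z\ge k$ such that
\[
z^*\Omega_jz'=0\qquad\text{for all }z,z'\in Z\text{ and }0\le j\le\gen.
\]
\end{thm}

\begin{proof}
We first express the identity $q^*\Omega q=0$ through linear relations. Put $E=\spa_\C\{1,x_1,\dots,x_\gen\}$, $\cM=D^{1\times k}$ and $\cM^*=D^{k\times1}$. Let $\cN\subseteq E\otimes\cM$ and $\cN^*\subseteq\cM^*\otimes E$ be the kernels of multiplication; unmarked tensor products are over $\C$. We claim that
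\begin{equation}\label{e:kernel}
\ker\bigl(\cM^*\otimes E\otimes\cM\to D^{k\times k}\bigr)=\cM^*\otimes\cN+\cN^*\otimes\cM.
\end{equation}
The inclusion $\supseteq$ is clear. Modulo $\cM^*\otimes\cN$, an element of the kernel has the form $\sum_ic_i\otimes1\otimes d_i$ with $\sum_ic_id_i=0$. By \eqref{e:epic}, the tensor $\sum_ic_i\otimes d_i$ vanishes in $\cM^*\otimes_{\px}\cM$. It is therefore a sum of tensors $cx_j\otimes d-c\otimes x_jd$. Now \eqref{e:kernel} follows from
\[
cx_j\otimes1\otimes d-c\otimes1\otimes x_jd
=(cx_j\otimes1-c\otimes x_j)\otimes d+c\otimes(x_j\otimes d-1\otimes x_jd).
\]

Let $q_1,\dots,q_m$ be the rows of $q$, and let $\Omega_{ab}\in E$ be the entries of $\Omega$. Decompose $\sum_{a,b}q_a^*\otimes\Omega_{ab}\otimes q_b$ according to \eqref{e:kernel}. Choose a finite-dimensional complex subspace $\cM_0\subseteq\cM$ that contains the $q_a$ and is large enough that the decomposition takes place in $\cM_0^*\otimes E\otimes\cM_0$. Let the rows of $y\in D^{n\times k}$ be a complex basis of $\cM_0$, and write $q=\pi y$ with $\pi\in\mat{m\times n}$. In this basis the decomposition reads
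\[
\pi^*\Omega\pi=P_1+P_2^*,\qquad P_1y=P_2y=0,
\]
for $n\times n$ pencils $P_1,P_2$. Since $\Omega$ is hermitian, $P=\frac12(P_1+P_2)$ and $K=I_n$ satisfy
\begin{equation}\label{e:data}
\pi^*\Omega\pi=K^*P+P^*K,\qquad Py=0,\qquad\rk(\pi y)=k.
\end{equation}

Now consider all solutions of \eqref{e:data} with $\pi\in\mat{m\times n}$, $K\in\mat{l\times n}$, $y\in D^{n\times k}$ and $P$ an $l\times n$ pencil, where $l=0$ is allowed. Choose one for which $l+n$ is minimal. It has three properties.

\emph{The matrix $K$ is surjective.} Otherwise $K=YK'$, where $K'$ has fewer rows, and we could replace $(K,P)$ by $(K',Y^*P)$.

\emph{We have $\ker K\cap\ker\pi=0$.} If $z\ne0$ lies in both kernels, then \eqref{e:data} gives $K^*Pz=0$. Hence $Pz=0$, because $K^*$ is injective. After a change of basis, $z$ is the last basis vector of $\C^n$. We could then delete the last columns of $\pi,K,P$ and the last row of $y$.

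\emph{The pencil $P$ has rank $l$ over $D$.} Suppose its rank is $\rho<l$. Since $Py=0$ and $y\ne0$, also $\rho<n$. The substitution $(K,P)\mapsto(Y^{-*}K,YP)$ preserves \eqref{e:data}, as does a change of basis in $\C^n$. So we may assume that $P$ has the form in Proposition~\ref{p:FR}. Partition $K$, $\pi=(\pi_1\ \pi_2)$ and $y=\col(y_1,y_2)$ accordingly. From
\[
n_1+l_2=\rho\le\rk P_{11}+l_2
\]
we see that $P_{11}$ has full column rank. As $P_{11}y_1=0$, we get $y_1=0$. Consequently
\[
\pi_2^*\Omega\pi_2=K_{22}^*P_{22}+P_{22}^*K_{22},\qquad P_{22}y_2=0,\qquad\pi_2y_2=\pi y.
\]
Since $l_2\le\rho<l$, this contradicts minimality.

Set $Z=\pi(\ker K)$. By \eqref{e:data}, every coefficient of $\Omega$ vanishes on $Z\times Z$. The three properties give
\[
\dim Z=n-l=\dim_D\ker P\ge\rk y\ge k.\qedhere
\]
\end{proof}

A hermitian matrix $T$ over $D$ is \textbf{anisotropic} if $\eta^*T\eta\ne0$ for every nonzero column $\eta$ over $D$.

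\begin{prop}\label{p:generic}
Let $k,m\ge1$. There are a free skew field $D$ and a matrix $W\in D^{m\times k}$ with the following property. Let $n\ge1$ and let $H$ be a hermitian form on $\C^{k+m}\otimes\C^n$. Assume that for every subspace $Y\subseteq\C^n$, the form $H$ is positive definite on some subspace of $\C^{k+m}\otimes Y$ of dimension $k\dim Y$. Then
\[
(\widehat W\otimes I_n)^*H(\widehat W\otimes I_n),\qquad\text{where }\widehat W=\col(I_k,W),
\]
is anisotropic over $D$.
\end{prop}

\begin{proof}
Let $D$ be the free skew field in self-adjoint variables $x_{ab},x'_{ab}$, for $1\le a\le m$ and $1\le b\le k+m$. Write
\[
\Xi=(x_{ab}+\mathrm ix'_{ab})_{a,b}=(\Xi_1\ \ \Xi_2),
\]
with $\Xi_2$ square. The pencil $\Xi_2$ takes the value $I_m$ at a scalar point, so it is invertible over $D$. Put $W=-\Xi_2^{-1}\Xi_1$. Then $\Xi\widehat W=0$.

Suppose that $\eta\ne0$ and that $\zeta=(\widehat W\otimes I_n)\eta$ satisfies $\zeta^*H\zeta=0$. Then $\zeta\ne0$, so $q=\zeta\oplus I_{mn}$ has rank $mn+1$. Moreover $q^*\Omega q=0$ for the hermitian pencil
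\[
\Omega=\begin{pmatrix}H&\Xi^*\otimes I_n\\\Xi\otimes I_n&0\end{pmatrix}.
\]
Let $Z$ be the subspace given by Theorem~\ref{t:AB}, so that $\dim Z>mn$. Write its elements as pairs $(z,y)$ with components $z_b,y_a\in\C^n$. For $(z,y),(z',y')\in Z$, the coefficients of $1$, $x_{ab}$ and $x'_{ab}$ give
\[
z^*Hz'=0,\qquad y_a^*z'_b+z_b^*y'_a=0,\qquad y_a^*z'_b-z_b^*y'_a=0.
\]
Let $Y\subseteq\C^n$ be the span of all components $z_b$ of all elements of $Z$. The last two equations show that all components $y_a$ lie in $Y^\perp$. Hence $Z_1=\{z:(z,y)\in Z\}\subseteq\C^{k+m}\otimes Y$ satisfies
\[
\dim Z_1\ge\dim Z-m(n-\dim Y)>m\dim Y.
\]
Thus $Z_1$ meets every subspace of $\C^{k+m}\otimes Y$ of dimension $k\dim Y$ nontrivially. But $H$ vanishes on $Z_1$, which contradicts the hypothesis.
\end{proof}

\section{A minimax theorem for the inertia}\label{s:minimax}

Suppose that each value of a pencil on a matrix convex set is positive semidefinite on a large subspace. Theorem~\ref{t:minimax} finds one subspace that works for all values at once, after scalars are extended to a stably finite $C^*$-algebra. The algebra is obtained from Lemma~\ref{l:completion}.

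\subsection{Quadratic modules and stably finite completions}

Let $S\ne0$ be a unital complex $*$-algebra. A \textbf{matrix quadratic module} is a sequence of sets $Q_l$ of hermitian elements of $\opm_l(S)$ such that
\[
I_l\in Q_l,\qquad Q_l+Q_l\subseteq Q_l,\qquad c^*Q_lc\subseteq Q_{l'}\quad(c\in S^{l\times l'}).
\]
For $a\in\opm_l(S)$ put $\|a\|=\inf\{\lambda>0:\lambda^2-a^*a\in Q_l\}$. If $-1\notin Q_1$, then the elements with $\|a\|<\infty$ form a $*$-subalgebra of $\opm_l(S)$, on which $\|\cdot\|$ is a $C^*$-seminorm \cite[Section 3]{Cim}. For $l=1$ we denote this subalgebra by $S_{\rm b}$. It contains every projection of $S$.

\begin{lem}\label{l:completion}
Assume that
\begin{enumerate}[\rm (i)]
\item a matrix $a\in\opm_l(S)$ is invertible whenever $a\eta=0$ has no nonzero solution $\eta\in S^l$;
\item if $a\in S$ and $-a^*a\in Q_1$, then $a=0$.
\end{enumerate}
Then there are a stably finite $C^*$-algebra $B$ and a unital $*$-homomorphism $\theta:S_{\rm b}\to B$ such that $\theta(a)\succeq0$ for all $a\in Q_l\cap\opm_l(S_{\rm b})$, and $\theta(p)\ne0$ for every nonzero projection $p\in S$.
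\end{lem}

\begin{proof}
By (ii), $-1\notin Q_1$. Let $\theta:S_{\rm b}\to B$ be the separated completion. Matrix units have seminorm at most $1$, and $\|a\oplus0\|=\|a\|$. Hence
\[
\max_{i,j}\|a_{ij}\|\le\|a\|\le\sum_{i,j}\|a_{ij}\|\qquad(a\in\opm_l(S)).
\]
So the bounded part of $\opm_l(S)$ is $\opm_l(S_{\rm b})$, and its separated completion is $\opm_l(B)$ with its unique $C^*$-norm. For hermitian $a$, the identity $2\lambda(\lambda\pm a)=(\lambda\pm a)^2+\lambda^2-a^2$ shows that
\begin{equation}\label{e:order}
\lambda\pm a\in Q_l\qquad\text{whenever }\lambda>\|a\|.
\end{equation}

If $a\in Q_l$ and $\lambda>\|a\|$, then
\[
\lambda^2-(\lambda-a)^2=\tfrac1{2\lambda}\bigl(a(2\lambda-a)a+(2\lambda-a)a(2\lambda-a)\bigr)\in Q_l.
\]
Thus $\|\lambda-\theta(a)\|\le\lambda$, and $\theta(a)\succeq0$. If $p$ is a projection with $\theta(p)=0$, then $\frac12-p\in Q_1$ by \eqref{e:order}. Hence $-p^*p=2p(\frac12-p)p\in Q_1$, and $p=0$. In particular, $B\ne0$.

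Finally, let $z\in\opm_l(B)$ be an isometry. Choose $a\in\opm_l(S_{\rm b})$ with $\|\theta(a)-z\|<\frac15$. Then $\|a^*a-1\|<\frac12$, so $a^*a-\frac12\in Q_l$. If $a\eta=0$, it follows that $-\eta^*\eta\in Q_1$. Then $-\eta_i^*\eta_i\in Q_1$ for each entry $\eta_i$, and $\eta=0$ by (ii). By (i), $a$ is invertible over $S$. Moreover
\[
2-a^{-*}a^{-1}=2a^{-*}\bigl(a^*a-\tfrac12\bigr)a^{-1}\in Q_l.
\]
So $\theta(a)$ has an inverse of norm at most $\sqrt2$. Since $\sqrt2/5<1$, the isometry $z$ is invertible.
\end{proof}

\subsection{The minimax theorem}

We need a version for two pencils, one for the constraints and one for the function $\mF$. The second pencil may be absent, that is, $m_2=k_2=0$.

\begin{thm}\label{t:minimax}
Let $\cW$ be a matrix convex set and let $\Omega^{(1)},\Omega^{(2)}$ be hermitian pencils of sizes $m_1,m_2$. Let $1\le k_1\le m_1$ and $0\le k_2\le m_2$. Assume that for all $n$ and all $X\in\cW_n$,
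\begin{equation}\label{e:lex}
\begin{gathered}
\nu(\Omega^{(1)}(X))\ge k_1n,\\
\nu(\Omega^{(1)}(X))=k_1n\quad\Longrightarrow\quad\nu(\Omega^{(2)}(X))\ge k_2n.
\end{gathered}
\end{equation}
Put $m=m_1+m_2$, $k=k_1+k_2$ and $\Omega=\Omega^{(1)}\oplus\Omega^{(2)}$. Then there are a separable stably finite $C^*$-algebra $B$, a nonzero projection $p\in B$ and $w\in B^{m\times k}$ such that
\[
w^*w=I_{k_1}\oplus pI_{k_2},\qquad(I_{m_1}\oplus pI_{m_2})w=w,
\]
and the pencil $w^*\Omega w$ is positive semidefinite on $\cW$.
\end{thm}

\begin{proof}
For $t\in\N$ put $k(t)=tk_1+k_2$ and $m(t)=tm_1+m_2$.

\emph{Step 1: a cone of forms.} Let
\[
\cC_n=\bigl\{(I_m\otimes T)^*\Omega(X)(I_m\otimes T):n'\in\N,\ X\in\cW_{n'},\ T\in\mat{n'\times n}\bigr\}.
\]
These sets contain $0$. They are closed under direct sums and compressions in the second tensor factor. Each $H\in\cC_n$ splits as $H^{(1)}\oplus H^{(2)}$, and we claim that
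\begin{equation}\label{e:count}
t\,\nu(H^{(1)})+\nu(H^{(2)})\ge k(t)n\qquad\text{for }t\ge k_2n.
\end{equation}
For $H=\Omega(X)$ with $X\in\cW_n$, this follows from \eqref{e:lex}: either $\nu(H^{(1)})\ge k_1n+1$, or $\nu(H^{(1)})=k_1n$ and $\nu(H^{(2)})\ge k_2n$. In general, let $\rho=\rk T$ and let $X'$ be the compression of $X$ to the range of $T$. Then $H^{(i)}$ is congruent to $\Omega^{(i)}(X')\oplus0$, where the first summand is absent if $\rho=0$. The zero block has size $m_i(n-\rho)\ge k_i(n-\rho)$. This proves \eqref{e:count}.

\emph{Step 2: the algebra.} Apply Proposition~\ref{p:generic} to $k(t)$ and $m(t)$ to obtain $D_t$ and $W_t$. Fix a free ultrafilter $\cU$ on $\N$ and form the algebraic ultraproduct
\[
S=\prod_{t\in\N}\opm_t(D_t)\Big/\cU.
\]
A square matrix over a skew field is invertible or has a nonzero kernel. Hence $S$ satisfies condition (i) of Lemma~\ref{l:completion}.

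Let $p\in S$ be the nonzero projection given by the $(1,1)$ matrix unit of each $\opm_t(D_t)$. Put
\[
P=I_{k_1}\oplus pI_{k_2},\qquad P'=I_{m_1}\oplus pI_{m_2}.
\]
At index $t$, these are diagonal projections of ranks $k(t)$ and $m(t)$. Placing $W_t$ in the corresponding rows and columns, with zeros elsewhere, defines $W\in S^{m\times k}$ with $W=P'WP$.

For $H\in\cC_n$ and $T_1,T_2\in\her{n}$ with $T_1+T_2\succ0$, define
\[
\gamma(H,T_1,T_2)=(W\otimes I_n)^*(H+I_m\otimes T_1)(W\otimes I_n)+P\otimes T_2\in\opm_{kn}(S).
\]
Up to permutations of coordinates, this family is closed under direct sums. It contains $\gamma(0,0,1)=P$, whose first diagonal entry is $1$. Therefore
\[
Q_l=\{c^*\gamma c:\gamma\text{ in the family},\ c\text{ a matrix over $S$ with $l$ columns}\}
\]
defines a matrix quadratic module.

\emph{Step 3: anisotropy.} Let $\gamma=\gamma(H,T_1,T_2)$. We claim that
\begin{equation}\label{e:aniso}
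\eta\in(P\otimes I_n)S^{kn},\quad\eta^*\gamma\eta=0\qquad\Longrightarrow\qquad\eta=0.
\end{equation}
At index $t$, the restriction of $\gamma$ to the range of $P\otimes I_n$ is $(\widehat W_t\otimes I_n)^*H_t(\widehat W_t\otimes I_n)$, where
\[
H_t=\bigl(I_{k(t)}\otimes T_2\bigr)\oplus\Bigl(\bigl((H^{(1)})^{\oplus t}\oplus H^{(2)}\bigr)+I_{m(t)}\otimes T_1\Bigr).
\]
We check the hypothesis of Proposition~\ref{p:generic} for $t\ge k_2n$. Split a given subspace $Y\subseteq\C^n$ as $Y_+\oplus Y_-$, so that the form $T_2$ is positive definite on $Y_+$ and negative semidefinite on $Y_-$. The first block of $H_t$ is positive definite on $\C^{k(t)}\otimes Y_+$. The form $T_1$ is positive definite on $Y_-$, because $T_1+T_2\succ0$. By \eqref{e:count}, applied to the compression of $H$ to $Y_-$, the second block of $H_t$ is therefore positive definite on a subspace of $\C^{m(t)}\otimes Y_-$ of dimension $k(t)\dim Y_-$. The two subspaces together have dimension $k(t)\dim Y$, as required.

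So $(\widehat W_t\otimes I_n)^*H_t(\widehat W_t\otimes I_n)$ is anisotropic for all large $t$. If $\eta$ is as in \eqref{e:aniso}, then for $\cU$-almost all $t$, each of the $t$ columns of its $t$-th component is isotropic for this form, and hence zero. This proves \eqref{e:aniso}.

Condition (ii) of Lemma~\ref{l:completion} follows. Indeed, if $-a^*a=c^*\gamma c$, apply \eqref{e:aniso} to $\gamma\oplus P$ and the column $\col((P\otimes I_n)c,a,0,\dots,0)$.

\emph{Step 4: completion.} Let $\theta:S_{\rm b}\to B$ be given by Lemma~\ref{l:completion}. For $\ve>0$, the set $Q_k$ contains
\[
\gamma(0,-1,1+\ve)=(1+\ve)P-W^*W,\qquad\gamma(0,1,\ve-1)=W^*W-(1-\ve)P.
\]
The first element shows that the entries of $W$ lie in $S_{\rm b}$. The two together show that $w=\theta(W)$ satisfies $w^*w=\theta(P)$. Also $\theta(P')w=w$ and $\theta(p)\ne0$. For $X\in\cW_n$, apply $\theta$ to $\gamma(\Omega(X),0,\ve I_n)$ and let $\ve\to0$. This gives $(w^*\Omega w)(X)\succeq0$. To finish, replace $B$ by the $C^*$-subalgebra generated by $1$, $\theta(p)$ and the entries of $w$.
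\end{proof}

\begin{rem}
For a single pencil, the converse holds as well. Let $\Pi$ be the spectral projection of $\Omega(X)$ for $[0,\infty)$. Then $\Omega(X)\preceq\lambda\Pi-\ve I$ for some $\lambda,\ve>0$. If $w\in B^{m\times k}$ is an isometry with $(w^*\Omega w)(X)\succeq0$, then $\Pi(w\otimes I_n)$ is left invertible. Stable finiteness gives $\nu(\Omega(X))=\rk\Pi\ge kn$.
\end{rem}

\section{The nonconvex rational Positivstellensatz}\label{s:pos}

We now linearize $\mF$ and $\mG$ (Lemma~\ref{l:lin}) and apply the minimax theorem. This gives certificates for matrix-valued functions on any matrix convex set (Theorem~\ref{t:finite}), from which Theorem~\ref{t:A} follows.

\begin{lem}\label{l:lin}
Let $\mF=\sum_iC_i\otimes\rr_i$ be hermitian, with $C_i\in\mat{d}$. There are a hermitian pencil $\Omega_\mF$ of size $d+2de$ and an invertible matrix $U_\mF$ such that $U_\mF$ and $U_\mF^{-1}$ have entries in $V$ and
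\begin{equation}\label{e:lin}
\Omega_\mF=U_\mF^*\bigl(\mF\oplus I_{de}\oplus(-I_{de})\bigr)U_\mF.
\end{equation}
For $X\in\her{n}^\gen$,
\begin{equation}\label{e:inertia}
\begin{aligned}
\nu(\Omega_\mF(X))&=den+\nu(\mF(X))&&\text{if }X\in\hdom r,\\
\nu(\Omega_\mF(X))&>den&&\text{if }X\notin\hdom r.
\end{aligned}
\end{equation}
In a fixed basis of $V$, the norms of the coefficients of $\Omega_\mF$ and $U_\mF^{\pm1}$ are bounded in terms of $\max_i\|C_i\|$, independently of $d$.
\end{lem}

\begin{proof}
Put $\mathbf M=I_d\otimes M$, $\mathbf v=I_d\otimes v$ and $\mathbf C=\frac12\sum_iC_i\otimes u_i^*$, so that $\mathbf C\mathbf M^{-1}\mathbf v=\frac12\mF$. Define
\[
\Omega_\mF=\begin{pmatrix}0&\mathbf C&-\mathbf v^*\\\mathbf C^*&0&\mathbf M^*\\-\mathbf v&\mathbf M&0\end{pmatrix},
\qquad
U=\begin{pmatrix}I&0&0\\-\mathbf v&\mathbf M&0\\\mathbf M^{-*}\mathbf C^*&0&I\end{pmatrix}.
\]
Multiplying out gives
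\[
\Omega_\mF=U^*\begin{pmatrix}\mF&0&0\\0&0&I\\0&I&0\end{pmatrix}U,
\qquad
U^{-1}=\begin{pmatrix}I&0&0\\\mathbf M^{-1}\mathbf v&\mathbf M^{-1}&0\\-\mathbf M^{-*}\mathbf C^*&0&I\end{pmatrix}.
\]
Hence $U_\mF=\bigl(I\oplus\frac1{\sqrt2}\bigl(\begin{smallmatrix}I&I\\I&-I\end{smallmatrix}\bigr)\bigr)U$ satisfies \eqref{e:lin}, and the norm bounds can be read from these formulas. Evaluating \eqref{e:lin} gives the first line of \eqref{e:inertia}. For the second, note that the form $\Omega_\mF(X)$ vanishes on $0\oplus\C^{den}\oplus\ker\mathbf M(X)^*$.
\end{proof}

\begin{thm}\label{t:finite}
Let $\cW$ be a matrix convex set.
\begin{enumerate}[\rm (a)]
\item Let $\cK=\C^d$, and suppose $\mF(X)\succeq0$ for all $X\in\cW\cap\hdom r$ with $\mG(X)\succ0$. Then there are $B,p,\iota,\rt,\rs,\qq,\uu$ as in Theorem~\ref{t:A}, with $B$ separable and $\iota$ multiplicative, and a hermitian pencil $\Lambda$ over $B$ that is positive semidefinite on $\cW$, such that
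\begin{equation}\label{e:certW}
\rt^*\bigl(1-p+\iota(\mF)\bigr)\rt=\rs^*\rs+\qq^*\mG\qq+\Lambda,\qquad\uu\col(\rt,\rs,\qq)=1.
\end{equation}
The norms of the coefficients of $\rt,\rs,\qq,\uu,\Lambda$ are bounded in terms of $\mG$ and $\max_i\|C_i\|$, independently of $d$.
\item Let the $r_i$ be polynomials, and suppose $\nu(-\mG(X))\ge n$ for all $n$ and all $X\in\cW_n$. Put $l=he$. Then there are a stably finite $B$, matrices $\rt,\rs,\qq,\uu$ over $B\otimes V$ with $\rt$ of size $l\times(l+1)$, and a hermitian pencil $\Lambda$ over $\opm_{l+1}(B)$ that is positive semidefinite on $\cW$, such that
\[
\rt^*\rt=\rs^*\rs+\qq^*\mG\qq+\Lambda,\qquad\uu\col(\rt,\rs,\qq)=I_{l+1}.
\]
\end{enumerate}
\end{thm}

\begin{proof}
(a) Take
\[
\Omega^{(1)}=\Omega_{-\mG},\quad k_1=he,\qquad\Omega^{(2)}=\Omega_\mF,\quad k_2=d+de.
\]
Let $X\in\cW_n$. By \eqref{e:inertia}, $\nu(\Omega^{(1)}(X))\ge k_1n$, with equality exactly when $X\in\hdom r$ and $\mG(X)\succ0$. In that case $\mF(X)\succeq0$, so $\nu(\Omega^{(2)}(X))=k_2n$. Thus Theorem~\ref{t:minimax} provides an algebra $B_0$, a projection $p_0\ne0$ and a matrix $w$. Put $P=w^*w$ and
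\[
B=P\opm_k(B_0)P,\qquad\iota(C)=0_{he}\oplus p_0C\oplus0_{de},\qquad p=\iota(I_d),\qquad\Lambda=w^*\Omega w.
\]
Then $B$ is separable and stably finite, and $\iota$ is an injective $*$-homomorphism. With $U=U_{-\mG}\oplus U_\mF$, write
\[
Uw=\col(\qq_0,\rt_1,\rs_1,\rt_2,\rt_3,\rs_2),
\]
where the blocks have $h,he,he,d,de,de$ rows. By \eqref{e:lin},
\begin{equation}\label{e:expand}
\Lambda=-\qq_0^*\mG\qq_0+\rt_1^*\rt_1-\rs_1^*\rs_1+\rt_2^*\mF\rt_2+\rt_3^*\rt_3-\rs_2^*\rs_2.
\end{equation}
All blocks are fixed by right multiplication by $P$. Since $U_\mF$ has scalar coefficients, the last three are fixed by left multiplication by $p_0$. Hence the $k\times k$ matrices
\[
\rt=\col(\rt_1,\rt_2,\rt_3),\qquad\rs=\col(\rs_1,0,\rs_2)
\]
belong to $B\otimes V$. Let the $j$-th entry of $\qq\in(B\otimes V)^h$ be the $k\times k$ matrix whose first row is the $j$-th row of $\qq_0$ and whose other rows vanish. Then \eqref{e:expand} is the first identity in \eqref{e:certW}.

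The rows of $Uw$ occur among those of $\col(\rt,\rs,\qq)$. So $Uw=R\col(\rt,\rs,\qq)$ for a scalar matrix $R$ of norm one. Since $w^*U^{-1}Uw=P$ is the unit of $B$, the row $\uu=w^*U^{-1}RP^{\oplus(h+2)}$ gives the second identity. The bounds follow from Lemma~\ref{l:lin} and $\|w\|=1$.

(b) Here every hermitian tuple lies in $\hdom r$. By \eqref{e:inertia}, Theorem~\ref{t:minimax} applies to the single pencil $\Omega_{-\mG}$ with $k_1=l+1$. It gives an isometry $w$ over a stably finite $B$. Put $\Lambda=w^*\Omega_{-\mG}w$ and $U_{-\mG}w=\col(\qq,\rt,\rs)$, with blocks of $h,l,l$ rows. The first identity follows from \eqref{e:lin}. To obtain $\uu$, reorder the block columns of $w^*U_{-\mG}^{-1}$.
\end{proof}

The next lemma is used each time a certificate is evaluated.

\begin{lem}\label{l:left}
Let $t,s,q,u$ and $T=T^*$, $G\succ0$, $\Lambda\succeq0$ be matrices over a $C^*$-algebra, with
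\[
t^*Tt=s^*s+q^*Gq+\Lambda,\qquad u\col(t,s,q)=I.
\]
Then $t$ is left invertible.
\end{lem}

\begin{proof}
The first identity gives $s^*s+q^*q\preceq\lambda t^*t$ for some $\lambda>0$. The second gives
\[
I\preceq\|u\|^2(t^*t+s^*s+q^*q)\preceq\|u\|^2(1+\lambda)t^*t.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:A}]
Assume \eqref{e:cert}, and let $X$ be an $n\times n$ tuple as in \eqref{e:pos}. Complete positivity gives $\psi(L\oplus1)(X)\succeq0$. By Lemma~\ref{l:left}, $\rt(X)$ is left invertible in the finite algebra $\opm_n(B)$, so it is invertible. Hence $(1-p+\iota(\mF))(X)\succeq0$. Compressing by $p$ gives $(\iota\otimes\id)(\mF(X))\succeq0$, and therefore $\mF(X)\succeq0$.

Conversely, assume \eqref{e:pos}. We first obtain \eqref{e:certW} with $\cW=\cD(L)$. For $\dim\cK<\infty$ this is Theorem~\ref{t:finite}(a). In general, apply that theorem to the compression of $\mF$ to each nonzero finite-dimensional subspace $\cK_\alpha\subseteq\cK$, with projection $P_\alpha$. Put
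\[
B=\prod_\alpha B_\alpha,\qquad p=(p_\alpha)_\alpha,\qquad\iota(C)=\bigl(\iota_\alpha(P_\alpha C|_{\cK_\alpha})\bigr)_\alpha.
\]
Then $B$ is stably finite and $\iota$ is a unital complete order embedding into $pBp$. By the uniform bounds, the individual certificates are the components of a certificate \eqref{e:certW} over $B$.

It remains to write $\Lambda=\psi(L\oplus1)$. Let $X_0,\dots,X_\gen\in\her{n}$ satisfy
\[
(I_\cH\oplus1)\otimes X_0+\sum_{j=1}^\gen(L_j\oplus0)\otimes X_j\succeq0.
\]
Then $X_0\succeq0$, and for $\ve>0$ the tuple $\bigl((X_0+\ve)^{-1/2}X_j(X_0+\ve)^{-1/2}\bigr)_{j\ge1}$ lies in $\cD(L)$. Evaluate $\Lambda$ there, conjugate by $(X_0+\ve)^{1/2}$ and let $\ve\to0$. This gives $\sum_{j=0}^\gen\Lambda_j\otimes X_j\succeq0$. Applied to real scalars and their negatives, this implication shows that
\[
\psi(I_\cH\oplus1)=\Lambda_0,\qquad\psi(L_j\oplus0)=\Lambda_j
\]
defines a linear map. Applied for all $n$, it shows that $\psi$ is completely positive.
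\end{proof}

\section{From certificates to matrix approximations}\label{s:approx}

In this section approximate representations of a $C^*$-algebra are described as matrix points of a free semialgebraic set. Theorems~\ref{t:B} and~\ref{t:C} then follow by evaluating the certificates of Theorem~\ref{t:finite} in a tensor product.

Let $A$ be a $C^*$-algebra, and consider nets of unital $*$-preserving linear maps $\varphi_i:A\to\mat{n_i}$. The algebra $A$ is \textbf{MF} if there is such a net with
\begin{equation}\label{e:MF}
\|\varphi_i(bc)-\varphi_i(b)\varphi_i(c)\|\to0,\qquad\|\varphi_i(b)\|\to\|b\|\qquad(b,c\in A).
\end{equation}
It is \textbf{quasidiagonal} if the $\varphi_i$ can moreover be taken unital completely positive (UCP); see \cite{BK,Voi} and \cite[Section 7.1]{BO}. Let $\|\cdot\|_2$ be the normalized Hilbert--Schmidt norm. Then $A$ has a \textbf{hyperlinear trace} if and only if there is a net with
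\begin{equation}\label{e:hyp}
\|\varphi_i(bc)-\varphi_i(b)\varphi_i(c)\|_2\to0,\qquad\limsup_i\|\varphi_i(b)\|<\infty\qquad(b,c\in A).
\end{equation}
This says that $A$ has a unital $*$-homomorphism into a tracial ultraproduct of matrix algebras. Finally, $A$ has an \textbf{amenable trace} if and only if \eqref{e:hyp} holds with UCP maps \cite[Section 6.2]{BO}.

We prove parts (a) and (b) of each theorem together. In \emph{case} (a), an \emph{admissible map} is a UCP map $A\to\mat{n}$. In \emph{case} (b), it is any unital $*$-preserving linear map $A\to\mat{n}$.

\subsection{Approximate representations as matrix points}\label{ss:encode}

Fix a nonempty finite set $\cF=\cF^*\subset A$ and $\ve>0$. Choose self-adjoint $a_1,\dots,a_\gen\in A$ such that $1,a_1,\dots,a_\gen$ are linearly independent and their span contains $\cF$ and $\cF\cF$. Write $a=(a_1,\dots,a_\gen)$. For $b$ in the span, let $z_b$ be the affine polynomial with $z_b(a)=b$. Then $z_b(\varphi(a))=\varphi(b)$ for every admissible $\varphi$. The set
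\[
\cW=\{\varphi(a):\varphi\text{ admissible}\}
\]
is matrix convex. In case (b) it consists of all hermitian tuples. Define the diagonal matrix polynomial
\[
\mG=\bigoplus_{b,c\in\cF}\bigl(\ve^2-(z_{bc}-z_bz_c)^*(z_{bc}-z_bz_c)\bigr)\ \oplus\ \bigoplus_{b\in\cF}\bigl((\|b\|+\ve)^2-z_b^*z_b\bigr).
\]
Then $\mG(a)\succ0$. Moreover, $\mG(\varphi(a))\succ0$ if and only if
\begin{equation}\label{e:good}
\|\varphi(bc)-\varphi(b)\varphi(c)\|<\ve,\qquad\|\varphi(b)\|<\|b\|+\ve\qquad(b,c\in\cF).
\end{equation}

\begin{lem}\label{l:eval}
Let $\Lambda$ be a hermitian pencil over a $C^*$-algebra $B$ that is positive semidefinite on $\cW$. In case {\rm (a)}, $\Lambda(a)\succeq0$ in $B\otimes_{\min}A$. In case {\rm (b)}, $\Lambda(a)\succeq0$ in every $C^*$-completion of $B\odot A$.
\end{lem}

\begin{proof}
In case (a), represent $A$ faithfully and unitally on a Hilbert space. Each compression $\varphi$ to a finite-dimensional subspace is admissible, so $(\id\otimes\varphi)(\Lambda(a))=\Lambda(\varphi(a))\succeq0$. Hence $\Lambda(a)\succeq0$. In case (b), $\Lambda$ is positive semidefinite at every real scalar point, so it is a positive constant.
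\end{proof}

\subsection{Quasidiagonality and the MF property}

\begin{proof}[Proof of Theorem~\ref{t:B}]
Suppose that a net of admissible maps satisfies \eqref{e:MF}, and let $B$ be stably finite. Let $\cU$ be an ultrafilter containing the tails of the net. Then
\begin{equation}\label{e:Phi}
\Phi:A\odot B\to\prod\nolimits_\cU\opm_{n_i}(B),\qquad\Phi(y)=\bigl((\varphi_i\otimes\id)(y)\bigr)_i,
\end{equation}
is a unital $*$-homomorphism into a stably finite norm ultraproduct. For a bounded functional $f$ on $B$, \eqref{e:MF} gives $\|(\id\otimes f)(y)\|\le\|f\|\,\|\Phi(y)\|$. So $\Phi$ is injective, and it induces a $C^*$-norm with stably finite completion. In case (a) this norm is dominated by the minimal one, and hence equals it.

Conversely, suppose that no net of admissible maps satisfies \eqref{e:MF}. Then there are $\cF$ and $\ve$ for which no admissible map satisfies both \eqref{e:good} and $\|\varphi(b)\|^2>\|b\|^2-\ve$ for all $b\in\cF$. The maps satisfying \eqref{e:good} are closed under direct sums. So there is one $b\in\cF$ such that $\|\varphi(b)\|^2\le\|b\|^2-\ve$ for all of them. With the notation of Subsection~\ref{ss:encode}, this means that the polynomial
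\[
\mF=\|b\|^2-\ve-z_b^*z_b
\]
is positive semidefinite at every $X\in\cW$ with $\mG(X)\succ0$. On the other hand, $\mF(a)\not\succeq0$.

Theorem~\ref{t:finite}(a) gives a stably finite $B$ and a polynomial certificate \eqref{e:certW}, in which $\iota(\mF)=p\otimes\mF$ and $p\ne0$. Let $E=B\otimes_{\min}A$ in case (a), and let $E$ be any $C^*$-completion of $B\odot A$ in case (b). Evaluate \eqref{e:certW} at $a$. By Lemmas~\ref{l:eval} and~\ref{l:left}, $\rt(a)$ is left invertible in $E$. If it were invertible, then $(1-p)\otimes1+p\otimes\mF(a)\succeq0$. Since $c\mapsto p\otimes c$ is an injective $*$-homomorphism from $A$ to $E$, this would give $\mF(a)\succeq0$. Hence $E$ is infinite.
\end{proof}

\subsection{Amenable and hyperlinear traces}

\begin{proof}[Proof of Theorem~\ref{t:C}]
Write $\otimes$ for $\otimes_{\min}$ in case (a) and for $\otimes_{\max}$ in case (b).

Suppose that a net of admissible maps satisfies \eqref{e:hyp}, and let $B$ be stably finite. A quasitrace on $B$ induces normalized quasitraces $\sigma_i$ on $\opm_{n_i}(B)$, which restrict to the normalized traces on $\mat{n_i}$. Their limit $\sigma$ is a quasitrace on the ultraproduct in \eqref{e:Phi}. Let $J=\{y:\sigma(y^*y)=0\}$. By \eqref{e:hyp}, the elements $\bigl((\varphi_i(bc)-\varphi_i(b)\varphi_i(c))\otimes1\bigr)_i$ lie in $J$. So the map $\Phi$ of \eqref{e:Phi} is a unital $*$-homomorphism modulo $J$. It extends to $A\otimes_{\max}B$, and in case (a) it is contractive for the minimal norm. Thus $A\otimes B$ has a quasitrace and is not properly infinite.

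Conversely, suppose that $A\otimes B$ is not properly infinite for any stably finite $B$. Fix $\cF$ and $\ve=1/s$ with an integer $s\ge2$, and let $a,\cW,\mG$ be as in Subsection~\ref{ss:encode}. We claim that some admissible $\varphi:A\to\mat{n}$ satisfies
\begin{equation}\label{e:few}
\nu\bigl(-\mG(\varphi(a))\bigr)<\ve n.
\end{equation}
Otherwise Theorem~\ref{t:finite}(b) applies to $\mG^{\oplus s}$. By Lemmas~\ref{l:eval} and~\ref{l:left}, $\rt(a)$ is then a left invertible $l\times(l+1)$ matrix over $B\otimes A$. So $I_{l+1}$ is Murray--von Neumann subequivalent to $I_l$, and by iteration so is $I_{2l}$. This makes $A\otimes\opm_l(B)$ properly infinite, contrary to the assumption.

Take $\varphi$ as in \eqref{e:few}. Let $\Pi\in\mat{n}$ be the projection onto the intersection of the spectral subspaces for $(0,\infty)$ of the diagonal entries of $\mG(\varphi(a))$. Then $\rk(I-\Pi)<\ve n$, and for $b,c\in\cF$,
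\[
\|(\varphi(bc)-\varphi(b)\varphi(c))\Pi\|\le\ve,\qquad\|\varphi(b)\Pi\|\le\|b\|+\ve.
\]
The compression $\varphi'$ of $\varphi$ to the range of $\Pi$ is admissible, and
\[
\varphi'(bc)-\varphi'(b)\varphi'(c)=\Pi\bigl(\varphi(bc)-\varphi(b)\varphi(c)\bigr)\Pi+\Pi\varphi(b)(I-\Pi)\varphi(c)\Pi.
\]
The last term has rank less than $\ve n$. Since $\cF=\cF^*$, its norm is at most $(\|b\|+\ve)(\|c\|+\ve)$. Therefore $\|\varphi'(b)\|\le\|b\|+\ve$ and
\[
\|\varphi'(bc)-\varphi'(b)\varphi'(c)\|_2\le\ve+(\|b\|+\ve)(\|c\|+\ve)\sqrt{\ve/(1-\ve)}\qquad(b,c\in\cF).
\]
As $\cF$ and $s$ increase, these maps form a net satisfying \eqref{e:hyp}.
\end{proof}

\subsection{The role of the coefficient algebra}\label{ss:sharp}

Finiteness cannot be omitted from Theorem~\ref{t:A}. If $\rt$ is a constant isometry with $p\rt=0$, then \eqref{e:cert} holds for every $\mF$, with $\rs=1$, $\qq=0$ and $\psi=0$.

Nor can $B$ be required to be finite-dimensional, or even MF. Let $A$ be a stably finite $C^*$-algebra that is not MF. The existence of such algebras was first deduced from \cite{JNVWY}. It also follows from Corollary~\ref{c:groups}: the stably finite algebra provided there for a nonamenable group has no tracial state, whereas every MF algebra has one. Let $\mF$, $\mG$ and $a$ be as in the proof of Theorem~\ref{t:B}(b), and take $L=I$. Then \eqref{e:pos} holds. That proof shows that for any certificate \eqref{e:cert}, every $C^*$-completion of $B\odot A$ is infinite. Since $A$ is stably finite, Theorem~\ref{t:B}(b) applied to $B$ shows that $B$ is not MF.

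\begin{thebibliography}{JNVWY}

\bibitem[Ame]{Ame} M. Amer, \emph{Quadratische Formen \"uber Funktionenk\"orpern}, dissertation, Mainz, 1976.

\bibitem[BH]{BH} B. Blackadar and D. Handelman, \emph{Dimension functions and traces on $C^*$-algebras}, J. Funct. Anal. 45 (1982), 297--340.

\bibitem[BK]{BK} B. Blackadar and E. Kirchberg, \emph{Generalized inductive limits of finite-dimensional $C^*$-algebras}, Math. Ann. 307 (1997), 343--380.

\bibitem[BR]{BR} B. Blackadar and M. R{\o}rdam, \emph{On the OpenAI resolution of the quasitrace problem for $C^*$-algebras}, arXiv:2612.08292.

\bibitem[BCR]{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[Bro]{Bro} N. P. Brown, \emph{On quasidiagonal $C^*$-algebras}, arXiv:math/0008181.

\bibitem[BD]{BD} N. P. Brown and M. Dadarlat, \emph{Extensions of quasidiagonal $C^*$-algebras and K-theory}, arXiv:math/0008182.

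\bibitem[BO]{BO} N. P. Brown and N. Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem[Bru]{Bru} A. Brumer, \emph{Remarques sur les couples de formes quadratiques}, C. R. Acad. Sci. Paris S\'er. A-B 286 (1978), A679--A681.

\bibitem[Cim]{Cim} J. Cimpri\v{c}, \emph{A representation theorem for Archimedean quadratic modules on $*$-rings}, Canad. Math. Bull. 52 (2009), 39--52.

\bibitem[Coh]{Coh} P. M. Cohn, \emph{Skew fields: theory of general division rings}, Cambridge Univ. Press, 1995.

\bibitem[FR]{FR} M. Fortin and C. Reutenauer, \emph{Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank}, S\'em. Lothar. Combin. 52 (2004), Art. B52f.

\bibitem[GS]{GS} I. Goldbring and T. Sinclair, \emph{Robinson forcing and the quasidiagonality problem}, arXiv:1608.00682.

\bibitem[Haa]{Haa} U. Haagerup, \emph{Quasitraces on exact $C^*$-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. 36 (2014), 67--92.

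\bibitem[Hel]{Hel} J. W. Helton, \emph{``Positive'' noncommutative polynomials are sums of squares}, Ann. of Math. 156 (2002), 675--694.

\bibitem[HKM]{HKM} J. W. Helton, I. Klep and S. McCullough, \emph{The convex Positivstellensatz in a free algebra}, Adv. Math. 231 (2012), 516--534.

\bibitem[HMS]{HMS} J. W. Helton, T. Mai and R. Speicher, \emph{Applications of realizations (aka linearizations) to free probability}, J. Funct. Anal. 274 (2018), 1--79.

\bibitem[HM]{HM} J. W. Helton and S. McCullough, \emph{A Positivstellensatz for non-commutative polynomials}, Trans. Amer. Math. Soc. 356 (2004), 3721--3737.

\bibitem[JNVWY]{JNVWY} Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen, \emph{$\mathrm{MIP}^*=\mathrm{RE}$}, arXiv:2001.04383.

\bibitem[JKM]{JKM} A. Jindal, I. Klep and S. McCullough, \emph{Operator-valued Positivstellens\"atze on matrix convex sets and free products of finite abelian groups}, arXiv:2604.27062.

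\bibitem[JKV]{JKV} A. Jindal, I. Klep and J. Vol\v{c}i\v{c}, \emph{Noncommutative rational Positivstellens\"atze with operator coefficients}, arXiv:2611.17493.

\bibitem[KVV]{KVV} D. S. Kaliuzhnyi-Verbovetskyi and V. Vinnikov, \emph{Noncommutative rational functions, their difference-differential calculus and realizations}, Multidimens. Syst. Signal Process. 23 (2012), 49--77.

\bibitem[McC]{McC} S. McCullough, \emph{Factorization of operator-valued polynomials in several non-commuting variables}, Linear Algebra Appl. 326 (2001), 193--203.

\bibitem[OAI]{OAI} OpenAI, \emph{A counterexample to Kaplansky's quasitrace conjecture and failure of tensor-product stable finiteness}, preprint, September 2026, \url{github.com/openai/math}.

\bibitem[Oza]{Oza} N. Ozawa, \emph{The hyperfinite $\mathrm{II}_1$ factor is not quasidiagonal}, arXiv:2609.08892.

\bibitem[Voi]{Voi} D. Voiculescu, \emph{A note on quasi-diagonal $C^*$-algebras and homotopy}, Duke Math. J. 62 (1991), 267--271.

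\bibitem[Vol]{Vol} J. Vol\v{c}i\v{c}, \emph{Hilbert's 17th problem in free skew fields}, Forum Math. Sigma 9 (2021), e61.

\bibitem[Zal]{Zal} A. Zalar, \emph{Operator Positivstellens\"atze for noncommutative polynomials positive on matrix convex sets}, J. Math. Anal. Appl. 445 (2017), 32--80.

\end{thebibliography}

\end{document}
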